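\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\pics}{\mathfrak{pic}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\Pic}{\operatorname{\mathcal{P}ic}}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\LMod}{LMod}
\DeclareMathOperator{\colim}{colim}

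\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cons}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem*{setup}{Basic problem}

\title{A logarithm for chromatic Picard groups at all heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an exact sequence describing the Picard group of $E_n^{hG}$ at every height $n$ and prime $p$, for every closed subgroup $G$ of the Morava stabilizer group. Its terms come from a spectrum with the same monochromatic layers as $E_n^{hG}$, and from Galois cohomology with coefficients in the dual of the first $n+2$ stable stems. When $p-1$ does not divide $n$, it identifies the $p$-part of Hopkins' Picard group with $\pi_{-1}$ of the chromatic localization of $\gl_1L_{K(n)}S$. We prove a corresponding theorem for the $T(n)$-local category. At height $p-1$ with $p\geq5$, we find that the exotic invertible modules over higher real $K$-theory are twists by higher roots of unity.
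\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Invertible objects and descent}
Fix a prime $p$ and a height $n\geq1$. For a $K(n)$-local $\EE_\infty$-ring $R$, let $\pic(R)$ be the group of invertible $K(n)$-local $R$-modules. It is $\pi_0$ of the Picard spectrum $\pics(R)$. The central examples are the spectra $R=E_n^{hG}$ of \cite{DH}, where $E_n$ is Lubin--Tate theory over $\F_{p^n}$ and $G$ is a closed subgroup of the extended Morava stabilizer group $\G_n=\mathbb{S}_n\rtimes\mathrm{Gal}(\F_{p^n}/\F_p)$.

Finite subgroups give the higher real $K$-theories, whose Picard groups have been computed in several families \cite{HMS,BBHS,HLS}. The whole group gives the $K(n)$-local sphere, and then $\pic(R)$ is Hopkins' group $\pic_n$. Its algebraic approximation $\pic_n^{\mathrm{alg}}$ was determined by Barthel--Schlank--Stapleton--Weinstein \cite{BSSW}. The exotic subgroup $\kappa_n=\ker(\pic_n\to\pic_n^{\mathrm{alg}})$ is much less understood; see \cite{GHMR,BBGHPS} for height two and \cite{BLLLSZ} for height $p-1$.

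The usual tool is the descent spectral sequence
\[
H^s_c(G,\pi_t\pics(E_n))\Longrightarrow\pi_{t-s}\pics(E_n)^{hG}
\]
of \cite{MS,Mor,LZ}. Since $\pi_t\pics(E_n)\cong\pi_{t-1}E_n$ for $t\geq2$, it suggests that $\pic(R)$ should resemble $\pi_{-1}R$. Mathew and Stojanoska \cite{MS} proved that the differentials $d_r$ leaving row $t$ agree with the additive ones for $r\leq t-1$. On the diagonal $s=t$, Heard, Mathew and Stojanoska \cite{HMS} extended this to $r\leq(p-1)(t-1)$ and showed that the next differential is altered by a power operation. The alteration matters: at height $p-1$ it produces invertible modules with no counterpart in $\pi_{-1}R$. Their formula does not reach the later differentials, and for the $T(n)$-local sphere the spectral sequence itself is unavailable.

\begin{setup}
Describe $\pic(R)$ in terms of the additive homotopy theory of $R$, without restricting to a range, and identify the error term.
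\end{setup}

\subsection{The logarithm}
Our model is the logarithm of a $p$-adic field, which linearizes the units at the cost of the roots of unity. Let $L_n^f$ be finite localization away from type $n+1$, and put
\[
\uu(R)=(L_n^f\gl_1R)^\wedge_p .
\]
This spectrum depends only on an arbitrarily highly connected cover of $\gl_1R$. It is built from additive pieces: by the theorem of Bousfield and Kuhn, its monochromatic layers are
\begin{equation}\label{eq:layers}
M_j^f\uu(R)\simeq M_j^fR,\qquad 1\leq j\leq n.
\end{equation}
Localizing the Picard spectrum gives a map $\pics(R)\to\Sigma\uu(R)$, and so a homomorphism
\[
\log\colon\pic(R)\to\pi_{-1}\uu(R).
\]
The composite $\gl_1R\to\uu(R)\to L_{K(n)}R$ is Rezk's logarithm \cite{Rezk}. At height one it was extended to Picard spectra by Clausen \cite{Clausen}.

The roots of unity will be the homotopy groups $A_t=\pi_t\Sigma^{n+2}I_{\Z_p}$ of a shifted Anderson dual of the sphere. Thus $A_t=0$ for $t>n+2$, and
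\[
A_{n+2}=\Z_p,\qquad A_{n+1}=0,\qquad A_t=\Hom(\pi_{n+1-t}S,\Q_p/\Z_p)\quad(t\leq n).
\]
Let $\Gb$ be the preimage of $G$ in $\mathbb{S}_n\rtimes\mathrm{Gal}(\overline{\F}_p/\F_p)$. It acts on each $A_t$ through the chromatic cyclotomic character $\chi$ of \cite{CSY}, which on $\mathbb{S}_n$ is the determinant, or its inverse, according to convention. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $G\subset\G_n$ be a closed subgroup and $R=E_n^{hG}$. There is an exact sequence
\[
(\pi_0R)^\times_{(p)}\to\pi_0\uu(R)\to\HH^0(G)\to\pic(R)_{(p)}\xrightarrow{\ \log\ }\pi_{-1}\uu(R)\to\HH^1(G).
\]
Here $\HH^0(G)$ and $\HH^1(G)$ are finitely generated $\Z_p$-modules. They are computed by a spectral sequence $E_2^{s,t}\Rightarrow\HH^{s-t}(G)$, concentrated in $s\geq0$, with
\[
E_2^{s,t}=H^s_c(\Gb,A_t)\quad(t\geq0),\qquad E_2^{0,-1}\subset H^0(\Gb,A_{-1}).
\]
\end{theorem}

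In particular, the error involves only cohomology in degrees at most $n+3$, with coefficients on which the group acts by scalars.

The fiber of $\gl_1R\to L_n\gl_1R$ is the \emph{discrepancy spectrum} of Ando--Hopkins--Rezk \cite{AHR}. Hopkins and Lurie announced that, for algebraically closed Lubin--Tate theories, its connective cover is that of a shifted dual of the sphere. This was proved by Barthel--Carmeli--Schlank--Yanovski \cite{BCSY}, using the chromatic Nullstellensatz of Burklund--Schlank--Yuan \cite{BSY}. That theorem is the closest predecessor of ours. It stops two degrees short of what Picard groups require, and we must also carry it through profinite descent.

\subsection{Hopkins' Picard group and higher real $K$-theories}
A central element $z\in\Z_p^\times$ acts on $A_t$ by $z^{\pm n}$. This often forces the error term to vanish.

\begin{theorem}\label{thm:hopkins}
For all $n$ and $p$, the map
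\[
\log\colon(\pic_n)_{(p)}\to\pi_{-1}\uu(L_{K(n)}S)
\]
has finite kernel and cokernel. If $p-1$ does not divide $n$, it is an isomorphism, and it carries $\kappa_n$ onto the torsion subgroup. In that case $\kappa_n$ has a filtration with $n$ quotients, of which the $j$th is a subquotient of $\pi_{-1}M_jL_{K(n)}S$.
\end{theorem}

No inequality between $n$ and $p$ is assumed. One cannot replace $\uu(L_{K(n)}S)$ by $L_{K(n)}S$: for $n\geq2$ the group $\pic_n$ has rank two \cite{BSSW}, while $\pi_{-1}L_{K(n)}S$ has rank one \cite{BSSW2}.

When $p-1$ divides $n$ the error term can be nonzero, and it explains the exotic modules of \cite{HMS}. Let $\kappa(G)\subset\pic(E_n^{hG})$ be the subgroup of elements of descent filtration at least two.

\begin{theorem}\label{thm:eo}
Let $p\geq5$ and $n=p-1$, and let $G\subset\G_n$ be finite of order divisible by $p$. Then the map $\HH^0(G)\to\pic(E_n^{hG})_{(p)}$ induces an isomorphism
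\[
H^{n+2}_c(\Gb,\Z_p(\chi))\xrightarrow{\ \cong\ }\kappa(G)\cong\Z/p.
\]
\end{theorem}

Thus these modules arise by twisting the group action along a map from $K(\Z_p,n+2)$, of the kind introduced by Sati and Westerland \cite{SW}. For related calculations with $KO$ and $TMF$, see \cite{HuiLuecke,LiLuecke}.

\begin{question}
Is $H^{n+2}_c(\Gb,\Z_p(\chi))\to\pic(E_n^{hG})_{(p)}$ injective for every finite $G\subset\mathbb{S}_n$, at every height?
\end{question}

\subsection{The telescopic case}
The categories $\Sp_{T(n)}$ and $\Sp_{K(n)}$ differ for $n\geq2$ \cite{BHLS}. Nevertheless the error term is the same for both. For a $T(n)$-local ring we use the Picard spectrum of $T(n)$-local modules. We write $\Gamma X$ for the fiber of $X\to X[1/p]$; by \eqref{eq:layers}, $\Gamma\uu(R)$ has a filtration with quotients $M_1^fR,\dots,M_n^fR$.

\begin{theorem}\label{thm:tel}
\begin{enumerate}
\item For every $T(n)$-local $\EE_\infty$-ring $R$, with $R'=L_{K(n)}R$, the spectrum $\pics(R)$ is $p$-locally the connective cover of
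\[
\pics(R')\times_{L_n^f\pics(R')}L_n^f\pics(R).
\]
\item Suppose that $p-1$ does not divide $n$, and let $R=L_{T(n)}S$. Then the logarithm embeds the derived $p$-completion of $\pic(\Sp_{T(n)})$ in $\pi_{-1}\uu(R)$ with torsion-free cokernel, and there is an exact sequence
\[
0\to(\pi_0R)^\times\otimes\Q_p/\Z_p\to\pi_{-1}\Gamma\uu(R)\to\pic(\Sp_{T(n)})[p^\infty]\to0.
\]
\end{enumerate}
\end{theorem}

Part (1) is in the spirit of the result announced by Burklund, Clausen and Levy that the two categories have the same finite Galois extensions (see \cite[Sec.~1.3]{CGT}).

These theorems are structural. They do not evaluate $\kappa_n$ numerically, since that would require the homotopy groups of the layers \eqref{eq:layers} and the maps attaching them.

\subsection{Organization}
Section~\ref{sec:log} sets up the logarithm. In Section~\ref{sec:LT} we determine its fiber for Lubin--Tate theory. Section~\ref{sec:main} proves Theorems~\ref{thm:main}, \ref{thm:hopkins} and~\ref{thm:tel}, and Section~\ref{sec:eo} proves Theorem~\ref{thm:eo}. Two descent statements, Proposition~\ref{prop:profinite} and Theorem~\ref{thm:nil}, are deferred to the second part, which is independent of Sections~\ref{sec:LT}--\ref{sec:eo}.

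\part{The exact sequence and its applications}

\section{Generalities on the logarithm}\label{sec:log}

In this section we fix notation and establish the formal properties of $\uu(R)$.

\subsection{Finite localization}
We work with $p$-local spectra. Write $L=L_n^f$, let $CX$ be the fiber of $X\to LX$, and let $M_j^fX$ be the fiber of $L_j^fX\to L_{j-1}^fX$. Mapping spectra are denoted by $\map$, and abelian groups are identified with Eilenberg--MacLane spectra. We use three standard facts \cite{HoveyStrickland,Bousfield}.
\begin{enumerate}[(L1)]
\item There is a tower of generalized Moore spectra $V_i$ of type $n+1$, with bottom cell in dimension zero, such that $CX\simeq\colim_i\map(V_i,X)$.
\item If $X$ is bounded above, then $LX$ is rational.
\item The functor $M_j^f$ inverts $T(j)$-equivalences. It agrees with $M_j$ on $L_n$-local spectra.
\end{enumerate}
By (L2), $\map(\Z,(LX)^\wedge_p)=0$ for every $X$. The chromatic tower gives natural finite filtrations of $\Gamma LX$ and of $(LX)^\wedge_p$, with quotients $M_j^fX$ and $(M_j^fX)^\wedge_p$ respectively, for $1\leq j\leq n$.

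\begin{definition}
A map of spectra is \emph{tight} if it is bijective on $\pi_i$ for $i\geq0$ and injective on $\pi_{-1}$. Equivalently, its fiber is concentrated in degrees $\leq-2$.
\end{definition}

\subsection{The logarithm and its fiber}
Let $\cC$ be either $\Sp_{T(n)}$ or the category of $L$-local spectra. Unless we say otherwise, $\cC=\Sp_{T(n)}$. Over a $K(n)$-local ring the $T(n)$-local and $K(n)$-local modules coincide, so this agrees with the introduction.

\begin{cons}
For a commutative algebra $R$ in $\cC$, let $P(R)$ be the $p$-localization of the Picard spectrum of $\mathrm{Mod}_R(\cC)$. Put
\[
d(R)=CP(R),\qquad D(R)=d(R)^\wedge_p .
\]
The cofiber of $\Sigma\gl_1R\to\pics(R)$ is bounded, so $(LP(R))^\wedge_p\simeq\Sigma\uu(R)$ by (L2). We obtain fiber sequences
\begin{equation}\label{eq:fiber}
D(R)\to P(R)^\wedge_p\xrightarrow{\ \log\ }\Sigma\uu(R),\qquad d(R)\to\Gamma P(R)\to\Sigma\Gamma\uu(R).
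\end{equation}
Since $d(R)$ is $p$-power torsion, $d(R)\simeq\Gamma D(R)$.
\end{cons}

\begin{prop}\label{prop:layers}
For $1\leq j\leq n$ there are equivalences $L_{T(j)}\uu(R)\simeq L_{T(j)}R$ and $M_j^f\uu(R)\simeq M_j^fR$, natural in $R$.
\end{prop}

\begin{proof}
This is the argument of \cite{Rezk}. The Bousfield--Kuhn functor $\Phi_j$ satisfies $\Phi_j\Omega^\infty\simeq L_{T(j)}$ and depends only on the base component of a pointed space \cite{Kuhn}. Subtracting $1$ identifies the base components of $GL_1R$ and $\Omega^\infty R$. Hence $L_{T(j)}\gl_1R\simeq L_{T(j)}R$. Now apply (L3).
\end{proof}

The next lemma is a weak form of \cite[Thm.~4.11]{AHR}.

\begin{lemma}\label{lem:bounded}
The spectra $d(R)$ and $D(R)$ are bounded above.
\end{lemma}

\begin{proof}
Let $V$ be finite of type $n+1$. For large $N$ we have $\Sigma^NV\simeq\Sigma^\infty Y$ with $Y$ connected, and then
\[
\pi_{N+1}\map(V,d(R))=[Y,GL_1R]=[Y,\Omega^\infty R]=0,
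\]
because $R$ is $L$-local. Dualizing, $V\otimes d(R)$ is bounded above for every such $V$.

Now take generalized Moore spectra $U_j=S/(v_0^{a_0},\dots,v_{j-1}^{a_{j-1}})$ for $0\leq j\leq n+1$. Suppose that $j\leq n$ and that $U_{j+1}\otimes d(R)$ is bounded above. Then $v_j^{a_j}$ acts bijectively on $\pi_*(U_j\otimes d(R))$ in large degrees. It has nonnegative degree, and it acts locally nilpotently because $Ld(R)=0$. Hence $U_j\otimes d(R)$ is bounded above. The claim follows by descending induction.
\end{proof}

Recall that an algebra is \emph{descendable} if the thick tensor ideal it generates contains the unit \cite[Sec.~3]{Galois}.

\begin{lemma}\label{lem:descent}
Let $R\to R^0$ be descendable in $\mathrm{Mod}_R(\cC)$, with cobar construction $R^\bullet$. Then $\pics(R)\to\Tot\pics(R^\bullet)$ is tight, and $\uu(R)\to\Tot\uu(R^\bullet)$ is an equivalence.
\end{lemma}

\begin{proof}
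Module categories satisfy descent along $R\to R^0$ by \cite[Prop.~3.22]{Galois}, so $\pics(R)\simeq\tau_{\geq0}\Tot\pics(R^\bullet)$. By \cite[Prop.~3.20]{Galois}, the Tot tower of $R^\bullet$ is pro-constant with value $R$. Its limit is therefore preserved by every exact functor, in particular by $(M_j^f(-))^\wedge_p$. By Proposition~\ref{prop:layers}, these functors are the quotients in a finite filtration of $\uu(-)$.
\end{proof}

\section{The fiber of the logarithm for Lubin--Tate theory}\label{sec:LT}

In this section $E$ denotes the Lubin--Tate theory of the height $n$ Honda formal group over $\overline{\F}_p$, and $\mathfrak m\subset\pi_0E$ is the maximal ideal. We determine $D(E)$ in the range that we need.

\subsection{Maps out of $\Z$}
The homotopy groups of $P(E)$ are $(\Z/2)_{(p)}$ in degree $0$, the group $1+\mathfrak m$ in degree $1$, and $\pi_{t-1}E$ in degrees $t\geq2$. In particular $P(E)$ is $p$-complete. We use two results from \cite[Secs.~1.2 and 8]{BSY}.

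\begin{theorem}[Burklund--Schlank--Yuan]\label{thm:BSY}
\begin{enumerate}
\item A map from a connective spectrum to $\pics(E)$ is null if and only if its $T(n)$-local Thom spectrum is nonzero.
\item There is an equivalence $\tau_{\geq0}\map(\Z,\pics(E))\simeq\Sigma^{n+2}\Z_p\oplus\Sigma\overline{\F}_p^\times$.
\end{enumerate}
\end{theorem}

We need the second statement in one more degree.

\begin{prop}\label{prop:ext}
There is an equivalence $\tau_{\geq-1}\map(\Z,P(E))\simeq\Sigma^{n+2}\Z_p$.
\end{prop}

\begin{proof}
Write $P=P(E)$. The fiber of $\pics(E)\to P$ is bounded, and its homotopy groups are torsion prime to $p$. Since the spectrum $\Z$ has finite type, $\map(\Z,P)$ is the $p$-localization of $\map(\Z,\pics(E))$. Theorem~\ref{thm:BSY}(2) gives the claim in degrees $\geq0$.

Let $T=\tau_{\geq1}S_{(p)}$. As $P$ is connective, the cofiber sequence $T\to S_{(p)}\to\Z_{(p)}$ gives an exact sequence
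\[
\pi_0P\to[T,P]\to\pi_{-1}\map(\Z,P)\to0.
\]
So let $f\colon T\to P$ be given. We show that $f$ comes from $\pi_0P$.

The torsion subgroup of $1+\mathfrak m$ is trivial for odd $p$, and is $\{\pm1\}$ for $p=2$. For $p=2$, the map $S\to P$ classifying $\Sigma E$ sends $\eta$ to the symmetry of $\Sigma E\otimes_E\Sigma E$, which is $-1$. After subtracting the restriction of this map if necessary, we may assume that $f$ is zero on $\pi_1$. We claim that $f$ is then null.

By the Kahn--Priddy theorem \cite{KP}, there is a map $\lambda\colon\Sigma^\infty BC_p\to T$ such that $\Omega^\infty\lambda$ has a section. The obstructions to a nullhomotopy of $f\lambda$ lie in the groups $H^t(C_p,\pi_tP)$ for $t\geq1$, with trivial action. The first obstruction vanishes by assumption. For even $t\geq2$ the coefficients are zero. For odd $t\geq3$ they are torsion-free, so the cohomology group is zero. Hence $f\lambda$ is null, and so $\Omega^\infty f$ is null as a map of spaces.

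Since $T$ is $p$-power torsion, $f$ lifts uniquely to $\pics(E)$. The same holds for maps out of $\Sigma^\infty BC_p$, so the lift is also null on underlying spaces. Its Thom spectrum is therefore $L_{T(n)}(E\otimes\Sigma^\infty_+\Omega^\infty T)$, which is nonzero. By Theorem~\ref{thm:BSY}(1), $f$ is null.
\end{proof}

\subsection{The dual of the sphere}
Recall that $I_{\Z_p}$ is characterized by natural exact sequences
\begin{equation}\label{eq:uct}
0\to\Ext(\pi_{N-1}X,\Z_p)\to[X,\Sigma^NI_{\Z_p}]\to\Hom(\pi_NX,\Z_p)\to0.
\end{equation}
The group $\pi_{n+2}\map(\Z,P(E))\cong\lim_r[\Sigma^n\Z/p^r,\gl_1E]$ is the Tate module of height $n$ roots of unity in $E$. The automorphisms of $E$ act on it through the cyclotomic character $\chi$, which is identified with the determinant in \cite[Thm.~5.8]{CSY}.

In degrees $\geq1$, the next statement is the theorem of \cite{BCSY} on the discrepancy spectrum.

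\begin{prop}\label{prop:LT}
There is a tight map $\theta\colon D(E)\to\Sigma^{n+2}I_{\Z_p}$. An automorphism $g$ of $E$ acts on $\pi_tD(E)$ by $\chi(g)$ for all $t\geq-1$.
\end{prop}

\begin{proof}
If $X$ is nonzero and bounded above, then $X$ and $\map(\Z,X)$ have the same top homotopy group, in the same degree. By (L2) we have $\map(\Z,D(E))\simeq\map(\Z,P(E))$. So Lemma~\ref{lem:bounded} and Proposition~\ref{prop:ext} show that the top homotopy group of $D(E)$ is $\Z_p$, in degree $n+2$. Use \eqref{eq:uct} to choose $\theta$ inducing an isomorphism in that degree.

We have $\map(\Z,\Sigma^{n+2}I_{\Z_p})\simeq\Sigma^{n+2}\Z_p$. By Proposition~\ref{prop:ext}, $\map(\Z,\fib\theta)$ is then concentrated in degrees $\leq-2$. Since $\fib\theta$ is bounded above, it too is concentrated in degrees $\leq-2$. Thus $\theta$ is tight.

In particular $\pi_{n+1}D(E)=0$. The maps $\theta g$ and $\chi(g)\theta$ agree on $\pi_{n+2}$, so they are homotopic by \eqref{eq:uct}. This proves the last claim, because $\theta$ is injective on $\pi_t$ for $t\geq-1$.
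\end{proof}

\subsection{Profinite families}
For a profinite set $X=\lim X_i$ and a $T(n)$-local $\EE_\infty$-ring $R$, put
\[
\Cont(X,R)=L_{T(n)}\colim_iR^{X_i}.
\]
Then $\pi_*\Cont(X,E)$ is the ring $\Cont(X,\pi_*E)$ of $\mathfrak m$-adically continuous functions.

\begin{prop}\label{prop:families}
The spectrum $P(\Cont(X,E))$ is $p$-complete. For $t\geq0$, evaluation at the points of $X$ identifies $\pi_tD(\Cont(X,E))$ with $\Cont(X,A_t)$.
\end{prop}

\begin{proof}
Write $R=\Cont(X,E)$. We first recall why $\pic(R)=\Cont(X,\Z/2)$; compare \cite{Mor,LZ}. Let $K=E/\mathfrak m$, with any associative $E$-algebra structure, and let $N$ be an invertible $R$-module. Then $K\otimes_EN$ is a compact module over $K\otimes_ER=\colim K^{X_i}$, so it is extended from some $K^{X_i}$. After partitioning $X$, it is a finite sum of shifts of $K\otimes_ER$. Evaluating at a point shows that there is one summand, which we may take in degree zero. Since $\pi_*(K\otimes_EN)$ is even and $N$ is $\mathfrak m$-complete, the generator lifts to $\pi_0N$. The resulting map $R\to N$ is an equivalence.

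The homotopy groups of $P(R)$ are thus $\Cont(X,\pi_tP(E))$. These are limits of groups of bounded $p$-power exponent, so $P(R)$ is $p$-complete.

By Proposition~\ref{prop:LT}, $\pi_jd(E)$ is zero for $j>n+1$, is $\Q_p/\Z_p$ for $j=n+1$, is $A_j$ for $0\leq j\leq n$, and is finite for $j=-1$. By Proposition~\ref{prop:profinite} below, for $j\geq-1$ the group $\pi_jd(R)$ consists of the locally constant functions $X\to\pi_jd(E)$. The second claim now follows from the exact sequences
\[
0\to\Ext(\Q_p/\Z_p,\pi_td(R))\to\pi_tD(R)\to\Hom(\Q_p/\Z_p,\pi_{t-1}d(R))\to0.\qedhere
\]
\end{proof}

\section{The Picard groups}\label{sec:main}

We now assemble the exact sequence, and then specialize to the two local spheres.

\subsection{The general case}
Let $G\subset\G_n$ be closed and $R=E_n^{hG}$. The map $R\to E_n$ is a descendable $K(n)$-local pro-Galois extension with group $G$; see \cite[Thm.~5.4.4]{Rognes} and \cite[Sec.~3]{LZ}. The unramified extension $E_n\to E$ has a retraction of $E_n$-modules. Hence $R\to E$ is descendable, and its cobar construction has terms
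\[
R^s\simeq\Cont(\Gb^{\,s},E).
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The fibers of the maps $\pics(R^s)\to P(R^s)$ are concentrated in degrees $0$ and $1$, and are torsion prime to $p$. Their totalization is therefore torsion prime to $p$. By Lemma~\ref{lem:descent}, it follows that
\[
P(R)\to\Tot P(R^\bullet)
\]
is tight. The target is $p$-complete by Proposition~\ref{prop:families}, and hence so is $P(R)$. Lemma~\ref{lem:descent} also gives $\uu(R)\simeq\Tot\uu(R^\bullet)$. Taking fibers of the logarithm, we find that
\begin{equation}\label{eq:Dtight}
D(R)\to\Tot D(R^\bullet)
\end{equation}
is tight.

Define $\HH^i(G)=\pi_{-i}\Tot D(R^\bullet)$. Then $\pi_0D(R)=\HH^0(G)$ and $\pi_{-1}D(R)\subset\HH^1(G)$. The exact sequence is the long exact sequence of the first fibration in \eqref{eq:fiber}.

The spectra $D(R^s)$ are concentrated in degrees $\leq n+2$, so the Bousfield--Kan spectral sequence of $D(R^\bullet)$ converges, with finitely many terms in each total degree. For $t\geq0$, Propositions~\ref{prop:LT} and~\ref{prop:families} identify $\pi_tD(R^\bullet)$ with the continuous cochains of $\Gb$ with values in $A_t$. The group $E_2^{0,-1}$ consists of invariant elements of $\pi_{-1}D(E)\subset A_{-1}$. No other terms contribute to $\HH^0(G)$ or $\HH^1(G)$.

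Finally, $\Gb$ is an extension of a compact $p$-adic Lie group by $\widehat\Z$. Its continuous cohomology with finitely generated $\Z_p$-coefficients is therefore finitely generated in each degree.
\end{proof}

\begin{cor}\label{cor:vanish}
Suppose that $p-1$ does not divide $n$ and that $G$ contains the central subgroup $\mu_{p-1}\subset\Z_p^\times$. Then $D(R)$ and $d(R)$ are concentrated in degrees $\leq-2$, and the logarithm is an equivalence
\[
\pics(R)_{(p)}\simeq\tau_{\geq0}\Sigma\uu(R).
\]
\end{cor}

\begin{proof}
Let $z$ generate $\mu_{p-1}$. Being central in $\Gb$, it acts trivially on $H^s_c(\Gb,A_t)$. It also acts by $z^{\pm n}$, and $z^{\pm n}-1$ is a unit. So these groups vanish. By \eqref{eq:Dtight}, $D(R)$ is concentrated in degrees $\leq-2$, and so is $d(R)=\Gamma D(R)$.
\end{proof}

\begin{example}
For $n=1$ we have $\uu(R)\simeq R$. For odd $p$, Corollary~\ref{cor:vanish} recovers $(\pic_1)_{(p)}\cong\pi_{-1}L_{K(1)}S\cong\Z_p$. For $p=2$ and $R=KO^\wedge_2$ we have $\pi_{-1}R=0$, so all of $\pic(R)=\Z/8$ comes from $\HH^0(\{\pm1\})$.
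\end{example}

\subsection{The $K(n)$-local sphere}
\begin{proof}[Proof of Theorem~\ref{thm:hopkins}]
Take $G=\G_n$. The central element $1+p$ shows that each $H^s_c(\Gb,A_t)$ is killed by $(1+p)^n-1$. Hence $\HH^0(G)$ and $\HH^1(G)$ are finite. This proves the first claim.

Suppose that $p-1$ does not divide $n$, so that $p$ is odd. The logarithm is an isomorphism by Corollary~\ref{cor:vanish}. In this case $\G_n$ has finite $p$-cohomological dimension, so $\kappa_n$ has a finite filtration by subquotients of the groups $H^t_c(\G_n,\pi_{t-1}E_n)$ with $t\geq3$. The action of the center shows that each is killed by a power of $p$. On the other hand, $(\pic_n^{\mathrm{alg}})_{(p)}$ is torsion-free: it is $\Z_p$ for $n=1$, and $\Z_p^2$ for $n\geq2$ by \cite{BSSW}. So $\kappa_n$ is the torsion subgroup of $(\pic_n)_{(p)}$.

The torsion subgroup of $\pi_{-1}\uu(R)$ is the image of $\pi_{-1}\Gamma\uu(R)$. Proposition~\ref{prop:layers} gives the filtration.
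\end{proof}

\subsection{The $T(n)$-local sphere}
The input here is Theorem~\ref{thm:nil} below, which says that $d(R)\to d(L_{K(n)}R)$ is tight.

\begin{proof}[Proof of Theorem~\ref{thm:tel}]
The fiber of $P(R)\to P(R')\times_{LP(R')}LP(R)$ is the fiber of $d(R)\to d(R')$. So (1) follows from Theorem~\ref{thm:nil}.

In the situation of (2), Theorem~\ref{thm:nil} and Corollary~\ref{cor:vanish} show that $d(R)$ is concentrated in degrees $\leq-2$. Then $D(R)$ is concentrated in degrees $\leq-1$, and $\pi_{-1}D(R)=\Hom(\Q_p/\Z_p,\pi_{-2}d(R))$ is torsion-free. The first sequence of \eqref{eq:fiber} gives
\[
0\to\Ext(\Q_p/\Z_p,\pic(R))\to\pi_{-1}\uu(R)\to\pi_{-1}D(R)\to0.
\]
The second gives $\pi_{-1}\Gamma\uu(R)\cong\pi_0\Gamma P(R)$. This group is an extension of $\pic(R)[p^\infty]$ by $\pi_1P(R)\otimes\Q_p/\Z_p$.
\end{proof}

When only one layer is involved, the answer is purely additive.

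\begin{cor}
Let $R$ be any $p$-local $\EE_\infty$-ring, and let $N$ be the fiber of $L_2^fR\to L_2R$. Consider the group of invertible $L_2^fR$-modules equipped with a trivialization over $L_2R$. Its $p$-power torsion subgroup is naturally isomorphic to $\pi_{-1}N$.
\end{cor}

\begin{proof}
Take $n=2$, let $\cC$ be the $L$-local category, and let $Q$ be the fiber of $P(L_2^fR)\to P(L_2R)$. By Theorem~\ref{thm:nil}, $\pi_0\Gamma Q\cong\pi_0\Gamma LQ$. The telescope conjecture holds at height one, so $L_1^fN=0$. Proposition~\ref{prop:layers} then gives $\Gamma LQ\simeq\Sigma N$.

It remains to see that $\pi_1Q$ is torsion, for then $\pi_0\Gamma Q$ is the torsion subgroup of $\pi_0Q$. The group $\pi_1Q$ is an extension of $1+\mathfrak a$ by the cokernel of $\pi_1L_2^fR\to\pi_1L_2R$, where $\mathfrak a$ is the kernel on $\pi_0$. Both this cokernel and $\mathfrak a$ are $p$-power torsion, and $\mathfrak a$ is a nil ideal by the nilpotence theorem. So $1+\mathfrak a$ is torsion as well.
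\end{proof}

\section{Higher real $K$-theories at height $p-1$}\label{sec:eo}

In this section $p$ is odd and $n=p-1$. We show that the logarithm kills the exotic invertible modules, and deduce Theorem~\ref{thm:eo}. By \cite[Rem.~3.7]{HMS}, it makes no difference here whether one uses all modules or $K(n)$-local ones.

We need the following facts from \cite[Secs.~1.4, 2.4 and 4.1]{HMS}. The first two come from the calculation of Hopkins and Miller.
\begin{enumerate}[(a)]
\item The quotient of $(\pi_0E_n)^{C_p}$ by the image of the trace is $\F_{p^n}$.
\item In the homotopy fixed point spectral sequence for $E_n^{hC_p}$, the first differential is $d_{2p-1}$. Stem $-1$ consists of copies of $\F_{p^n}$ on classes $e_c$ in bidegree $(s,t)=(2pc-1,2pc-2)$, for $c\geq1$. If $c\not\equiv1\bmod p$, then $e_c$ is hit by a $d_{2p-1}$ from row $t=2p(c-1)$. Otherwise $e_c$ supports a nonzero $d_{2n^2+1}$.
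\item If $G$ is finite of order divisible by $p$, then $\kappa(G)\cong\Z/p$, and this group lies in filtration $2p-1=2n+1$.
\end{enumerate}

\subsection{The lower layers}
Let $F$ be the fiber of the map $\Sigma\uu(E_n)\to\Sigma L_{T(n)}\uu(E_n)\simeq\Sigma E_n$. It is a spectrum with $C_p$-action.

\begin{lemma}\label{lem:exponent}
If $F'$ is $2(n-1)$-connective, then every equivariant map $F'\to F$ induces zero on $\pi_0(-)^{hC_p}$.
\end{lemma}

\begin{proof}
Fix $1\leq j<n$ and put $B=L_{K(j)}E_n$, so that $\pi_0B$ is the completion of $\pi_0E_n[u_j^{-1}]$ at $I_j=(p,u_1,\dots,u_{j-1})$. The invariant element $x=\prod_{g\in C_p}gu_j$ is not a unit of $\pi_0E_n$, so it is a trace by (a). It is a unit in $\pi_0B$, since $I_j$ and $I_{j+1}$ are invariant. Hence $1\in\pi_0B$ is a trace, say of $y$. The equivariant $B$-linear composite
\[
B\to\map(C_{p+},B)\simeq C_{p+}\otimes B\xrightarrow{\ y\ }B
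\]
is therefore an equivalence. Let $w\colon W\to S$ be the fiber of $S\to\map(C_{p+},S)$. It follows that $w\otimes N$ is equivariantly null for every equivariant $B$-module $N$, and in particular for $N=(M_jE_n)^\wedge_p$.

The spectrum $F$ has a filtration with quotients $(M_j^fF)^\wedge_p$. By Proposition~\ref{prop:layers}, the $n$th quotient is zero, and each of the others is the fiber of a self-map of $\Sigma(M_jE_n)^\wedge_p$. Thus $w^{\otimes e}\otimes F$ is null for $e=2(n-1)$.

The cofiber of $w^{\otimes e}$ is the dual of $Y_+$, where $Y$ is the $e$-fold join of $C_p$. So $F\to\map(Y_+,F)$ has an equivariant retraction. But $Y$ is a free $C_p$-complex of dimension $e-1$, so $\pi_0\map(Y_+,F')^{hC_p}=0$.
\end{proof}

\subsection{The exotic class}
\begin{prop}\label{prop:logzero}
The logarithm vanishes on $\kappa(C_p)$.
\end{prop}

\begin{proof}
We first check that $\pi_{-1}(\tau_{\geq2n}E_n)^{hC_p}=0$, by comparing its spectral sequence with the one in (b). If $c\not\equiv1\bmod p$, the source of the differential hitting $e_c$ lies in a row $t\geq2p$, so it is still present. If $c\equiv1\bmod p$, no nonzero multiple of $e_c$ is a permanent cycle, by naturality and $\F_{p^n}$-linearity. The spectral sequence converges completely, since its terms are finite in positive filtration and profinite in filtration zero. This proves the claim.

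By (c), an element of $\kappa(C_p)$ lifts to a class $x\in\pi_0(\tau_{\geq2n+1}P(E_n))^{hC_p}$. Let $F'$ be the fiber of
\[
\tau_{\geq2n+1}P(E_n)\to\tau_{\geq2n+1}\Sigma E_n .
\]
By the claim, $x$ lifts to $\pi_0(F')^{hC_p}$. The composite $F'\to P(E_n)\to\Sigma\uu(E_n)$ factors through $F$, and $F'$ is $2n$-connective. By Lemma~\ref{lem:exponent}, $x$ maps to zero in $\pi_{-1}\uu(E_n)^{hC_p}$. This group is $\pi_{-1}\uu(E_n^{hC_p})$, by Lemma~\ref{lem:descent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eo}]
The group $G$ contains a subgroup $C_p\subset\mathbb{S}_n$ of index prime to $p$. Restriction from $\pi_*\uu(E_n)^{hG}$ to $\pi_*\uu(E_n)^{hC_p}$ is therefore injective. By Proposition~\ref{prop:logzero}, the logarithm kills $\kappa(G)$. So $\kappa(G)\cong\Z/p$ lies in the image of $\HH^0(G)$.

Since $p\geq5$, we have $n+2<2p-3$. Hence $A_t=0$ for $-1\leq t\leq n+1$, and $\HH^0(G)=H^{p+1}_c(\Gb,\Z_p(\chi))$. Now $\Gb$ contains $C_p\times\widehat\Z$ with index prime to $p$, and $H^p(C_p,\Z_p)=0$. So this group injects into $H^{p+1}(C_p,\Z_p)=\Z/p$. It therefore maps isomorphically onto $\kappa(G)$.
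\end{proof}

\part{Descent tools}

\section{Truncated invariants of Picard spaces}\label{sec:psi}

In this section we study $d(R)$ one Moore spectrum at a time. Each stage depends only on an $\EE_m$-structure for some finite $m$, which lets us descend along rings that are not commutative.

\subsection{The functor $\Psi$}
Let $\cC$ be either of the categories of Section~\ref{sec:log}. If $A$ is an $\EE_m$-algebra in $\cC$, then $\LMod_A(\cC)$ is $\EE_{m-1}$-monoidal. Its space $\Pic(A)$ of invertible objects is a grouplike $\EE_{m-1}$-space.

\begin{cons}
Fix one of the spectra $V=V_i$ of (L1). Choose $k\geq3$ and a finite $(k-2)$-connected pointed complex $Y$ with $\Sigma^\infty Y\simeq\Sigma^{k-1}V$. For an $\EE_{k+2}$-algebra $A$ in $\cC$, define the loop space
\[
\Psi(A)=\Map_*(Y,B^k\Pic(A)).
\]
If $A$ is commutative, then $\Psi(A)\simeq\Omega^\infty\Sigma\map(V,P(A))$.
\end{cons}

By a \emph{monomorphism} of spaces we mean an inclusion of components. Let $R\to R'$ be a map of commutative algebras. By (L1), if $\Psi(R)\to\Psi(R')$ is a monomorphism for every $V$, then $d(R)\to d(R')$ is tight.

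\begin{lemma}\label{lem:psi}
The space $\Psi(A)$ is $k$-truncated, and $\Psi$ preserves finite products. If $\cC$ is the $L$-local category, then $\Psi$ preserves filtered colimits.
\end{lemma}

\begin{proof}
For $i\geq0$ we have
\[
\pi_{k+1+i}\Psi(A)=[\Sigma^iY,GL_1A]=[\Sigma^{i+k-1}V,A]=0,
\]
since $A$ is $L$-local. All components of a loop space are equivalent, so $\Psi(A)$ is $k$-truncated. The claim about products is clear.

In the $L$-local category the unit is compact, so invertible modules are perfect. Perfect modules commute with filtered colimits of rings, and hence so does $\Pic$; compare \cite[Prop.~2.4.1]{MS}. The functors $B^k$ and $\Map_*(Y,-)$ also preserve filtered colimits.
\end{proof}

An $\EE_{k+3}$-ring $B$ is an associative algebra in $\EE_{k+2}$-rings. It therefore gives a cosimplicial $\EE_{k+2}$-ring $B^{\otimes\bullet+1}$.

\begin{lemma}\label{lem:mono}
Let $B$ be a $p$-local $\EE_{k+3}$-ring. Suppose either that $B$ is descendable in $p$-local spectra, or that $\cC=\Sp_{T(n)}$ and $B$ is finite of type $n$. Then
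\[
\Psi(A)\to\Tot\Psi(A\otimes B^{\otimes\bullet+1})
\]
is a monomorphism.
\end{lemma}

\begin{proof}
The functor $B\otimes-$ on $\LMod_A(\cC)$ is conservative, and it preserves the totalizations of $B$-split cosimplicial objects. In the first case this holds because such objects have pro-constant Tot towers, by a thick subcategory argument. In the second case $B\otimes-$ preserves all limits. By \cite[Cor.~4.7.5.3]{HA}, as in the proof of \cite[Prop.~3.22]{Galois}, module categories satisfy descent. Hence $\Pic(A)\simeq\Tot\Pic(A\otimes B^{\otimes\bullet+1})$.

Put $Z=\Tot B^k\Pic(A\otimes B^{\otimes\bullet+1})$. The map $B^k\Pic(A)\to Z$ is an equivalence on $k$-fold loop spaces, so its source is $\tau_{\geq k}Z$. There is a fiber sequence
\[
\tau_{\geq k}Z\to\tau_{\geq k-1}Z\to K(\pi_{k-1}Z,k-1).
\]
Since $Y$ is $(k-2)$-connected, $\Map_*(Y,\tau_{\geq k-1}Z)\simeq\Map_*(Y,Z)$, and the space of pointed maps from $Y$ to the last term is discrete. This proves the lemma.
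\end{proof}

\subsection{Reduction modulo a Moore spectrum}
By a theorem of Burklund \cite{Burklund}, there is a generalized Moore spectrum $M$ of type $n$ with an $\EE_{k+3}$-structure. For a $T(n)$-local $\EE_\infty$-ring $R$, put
\[
\Theta(R)=\Tot\Psi(R\otimes M^{\otimes\bullet+1}).
\]
By Lemma~\ref{lem:mono}, $\Psi(R)\to\Theta(R)$ is a monomorphism.

Every module over $R\otimes M^{\otimes s+1}$ is already $T(n)$-local. So the terms of this totalization may be computed in the $L$-local category. The functor $-\otimes M$ carries $T(n)$-local colimits to colimits of spectra, and a totalization of $k$-truncated spaces is a finite limit. By Lemma~\ref{lem:psi}, $\Theta$ therefore preserves finite products and filtered colimits of $T(n)$-local $\EE_\infty$-rings.

\begin{prop}\label{prop:profinite}
Let $R$ be a $T(n)$-local $\EE_\infty$-ring and $X=\lim X_i$ a profinite set. For $j\geq-1$, the group $\pi_jd(\Cont(X,R))$ is the group of locally constant functions $X\to\pi_jd(R)$.
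\end{prop}

\begin{proof}
By (L1), it suffices to show that the first map in
\[
\colim_i\Psi(R)^{X_i}\to\Psi(\Cont(X,R))\to\Theta(\Cont(X,R))\simeq\colim_i\Theta(R)^{X_i}
\]
is an equivalence. The second map and the composite are monomorphisms. The components of the last space are the locally constant functions $X\to\pi_0\Theta(R)$, and the composite picks out those with values in $\pi_0\Psi(R)$. Every component of the middle space has this property, as one sees by evaluating at the points of $X$.
\end{proof}

\section{Descent along complex cobordism}\label{sec:MU}

The map $L_n^fS\to L_nS$ becomes an equivalence after tensoring with $MU$, but $MU$ is not descendable. In this section we replace it by a colimit of descendable $\EE_m$-rings. The idea of exchanging Adams filtration for multiplicative structure comes from \cite{Burklund}.

\subsection{Vanishing lines}
We recall the input to the vanishing line theorem of Hopkins and Smith; compare \cite[Sec.~4]{Nilpotence}.

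\begin{prop}\label{prop:smith}
For every $\epsilon>0$ there are a nonzero finite $p$-local spectrum $Z$ with even cells and a constant $c$ such that
\[
\Ext_{MU_*MU}^{f,a+f}(MU_*,MU_*Z)=0\qquad\text{for }f>\epsilon a+c.
\]
\end{prop}

\begin{proof}
Let $\mathcal P$ be the algebra of reduced powers, with $P^i=Sq^{2i}$ for $p=2$. Let $\mathcal P(r)$ be the subalgebra generated by $P^1,\dots,P^{p^r}$. J.~Smith's construction \cite[App.~C]{Ravenel}, applied to a large complex projective space, gives a nonzero $Z$ with even cells whose mod $p$ cohomology is free over $\mathcal P(r)$.

Let $N$ be a bounded below $\mathcal P$-module that is free over $\mathcal P(r)$. Then $\mathcal P\otimes_{\mathcal P(r)}N\to N$ is a surjection from a free module. Its kernel is again free over $\mathcal P(r)$, and it begins at least $p^{r+1}$ degrees higher than $N$. Iterating, $\Ext_{\mathcal P}^{s,t}(H^*Z,\F_p)$ vanishes for $t<p^{r+1}s-c'$, for some constant $c'$. The algebraic Novikov spectral sequence transfers this line to the Adams--Novikov $E_2$-term. Now take $r$ large.
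\end{proof}

\subsection{Descendable approximations}
We use the category of $MU$-synthetic spectra \cite{Pstragowski}, \cite[Sec.~9 and App.~A]{BHS}. It is stable and presentably symmetric monoidal. It receives a lax symmetric monoidal functor $\nu$ from spectra, which preserves the unit and those cofiber sequences that are short exact on $MU_*$. Inverting $\tau$ is a symmetric monoidal, colimit-preserving functor to spectra, with $\tau^{-1}\nu\simeq\mathrm{id}$.

Write $S^{a,f}=\Sigma^{-f}\nu S^{a+f}$ for the sphere of stem $a$ and filtration $f$. These bidegrees add under tensor products, and $\Sigma S^{a,f}=S^{a+1,f-1}$. If $X$ is bounded below, then $\nu X$ is $\tau$-complete and
\[
\pi_{a,f}(\nu X/\tau)=\Ext^{f,a+f}_{MU_*MU}(MU_*,MU_*X).
\]
So if these groups vanish for $f>\epsilon a+c$, the same is true of $\pi_{a,f}\nu X$.

\begin{prop}\label{prop:approx}
For every $m\geq1$ there is a sequence $B_1\to B_2\to\cdots$ of descendable $p$-local $\EE_m$-rings whose colimit $B_\infty$ satisfies $I\otimes B_\infty=0$ whenever $I\otimes MU=0$.
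\end{prop}

\begin{proof}
Put $q=m+2$. For $1\leq h\leq\infty$, let $W_h\to S$ be the fiber of the unit $S\to MU^{(2h)}$ of the $2h$-skeleton. Let $B_h$ be the $p$-localization of the free $\EE_m$-ring on the $\EE_0$-algebra $S\to S/W_h^{\otimes q}$. Then $B_\infty=\colim_hB_h$.

The map $W_\infty^{\otimes q}\otimes B_\infty\to B_\infty$ is null by construction. If $I\otimes MU=0$, this map becomes an equivalence after tensoring with $I$. Hence $I\otimes B_\infty=0$.

Now fix a finite $h$. The fiber $\widetilde W$ of $\nu S\to\nu MU^{(2h)}$ lifts $W_h$, and it is built from finitely many cells $S^{2i-1,1}$ with $1\leq i\leq h$. Let $\widetilde B$ be the free $\EE_m$-algebra on the $\EE_0$-algebra $\nu S/\widetilde W^{\otimes q}$, and let $\widetilde J$ be the fiber of its unit. The word length filtration on $\widetilde B$ gives an exhaustive filtration of $\widetilde J$ with quotients
\[
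\Sigma^{-1}\mathrm{Conf}_r(\mathbb R^m)_+\otimes_{\Sigma_r}(\Sigma\widetilde W^{\otimes q})^{\otimes r},\qquad r\geq1.
\]
The space $\mathrm{Conf}_r(\mathbb R^m)$ is equivalent to a finite free $\Sigma_r$-complex of dimension at most $mr$. A cell of dimension $b$ in it contributes cells $S^{a,f}$ with
\[
f=qr-r-b+1>r,\qquad a\leq(2h-1)qr+r+b-1\leq2hqr.
\]
It follows that $\widetilde J^{\otimes N}$ is built from cells $S^{a,f}$ with $f\geq N$ and $a\leq2hqf$.

Choose $Z$ as in Proposition~\ref{prop:smith}, with $\epsilon<1/(2hq)$. Its dual $Z^\vee$ has even cells, so $Z\otimes Z^\vee$ has a vanishing line of the same slope. For large $N$, we then have $\pi_{a,f}\nu(Z\otimes Z^\vee)=0$ for every cell $S^{a,f}$ of $\widetilde J^{\otimes N}$. A nullhomotopy of
\[
\widetilde J^{\otimes N}\to\nu S\to\nu(Z\otimes Z^\vee)
\]
can therefore be constructed one cell at a time.

Invert $\tau$, and let $J$ be the fiber of $S_{(p)}\to B_h$. We find that $J^{\otimes N}\otimes Z\to Z$ is null. So $Z$ lies in the thick tensor ideal generated by $B_h$. Since $Z$ has type zero, the thick subcategory theorem \cite{HopkinsSmith} shows that $S_{(p)}$ lies in this ideal too.
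\end{proof}

\subsection{The comparison}
\begin{theorem}\label{thm:nil}
\begin{enumerate}
\item If $\cC$ is the $L$-local category and $R$ is a commutative algebra in $\cC$, then $d(R)\to d(L_nR)$ is tight.
\item If $\cC=\Sp_{T(n)}$ and $R$ is a commutative algebra in $\cC$, then $d(R)\to d(L_{K(n)}R)$ is tight.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $V$ and $k$ as in Section~\ref{sec:psi}. We claim that, in the $L$-local category, $\Psi(A)\to\Psi(L_nA)$ is a monomorphism for every $\EE_{k+2}$-algebra $A$. This implies (1).

Take the rings $B_h$ of Proposition~\ref{prop:approx} with $m=k+3$. By Lemma~\ref{lem:mono}, each map $\Psi(A)\to\Tot\Psi(A\otimes B_h^{\otimes\bullet+1})$ is a monomorphism. By Lemma~\ref{lem:psi} the target commutes with the colimit over $h$. So
\[
\Psi(A)\to\Tot\Psi(A\otimes B_\infty^{\otimes\bullet+1})
\]
is a monomorphism, and the same holds for $L_nA$. The fiber of $A\to L_nA$ is $MU$-acyclic, hence $B_\infty$-acyclic. The two targets therefore agree, which proves the claim.

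For (2), apply the claim to $A=R\otimes M^{\otimes s+1}$, for which $L_nA\simeq L_{K(n)}R\otimes M^{\otimes s+1}$. Totalizing, $\Theta(R)\to\Theta(L_{K(n)}R)$ is a monomorphism. Since $\Psi\to\Theta$ is a monomorphism for both rings, so is $\Psi(R)\to\Psi(L_{K(n)}R)$.
\end{proof}

\begin{thebibliography}{BBGHPS}
\bibitem[AHR]{AHR} M.~Ando, M.~J.~Hopkins and C.~Rezk, \emph{Multiplicative orientations of $KO$-theory and of the spectrum of topological modular forms}, preprint, 2010.
\bibitem[BCSY]{BCSY} T.~Barthel, S.~Carmeli, T.~M.~Schlank and L.~Yanovski, \emph{The chromatic Fourier transform}, Forum Math. Pi 12 (2024), e8.
\bibitem[BSSWa]{BSSW} T.~Barthel, T.~M.~Schlank, N.~Stapleton and J.~Weinstein, \emph{On Hopkins' Picard group}, arXiv:2407.20958.
\bibitem[BSSWb]{BSSW2} T.~Barthel, T.~M.~Schlank, N.~Stapleton and J.~Weinstein, \emph{On the rationalization of the $K(n)$-local sphere}, arXiv:2402.00960.
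\bibitem[BBGHPS]{BBGHPS} A.~Beaudry, I.~Bobkova, P.~Goerss, H.-W.~Henn, V.-C.~Pham and V.~Stojanoska, \emph{The exotic $K(2)$-local Picard group at the prime $2$}, arXiv:2212.07858.
\bibitem[BBHS]{BBHS} A.~Beaudry, I.~Bobkova, M.~Hill and V.~Stojanoska, \emph{Invertible $K(2)$-local $E$-modules in $C_4$-spectra}, Algebr. Geom. Topol. 20 (2020).
\bibitem[BLLLSZ]{BLLLSZ} I.~Bobkova, A.~Lachmann, A.~Li, A.~Lima, V.~Stojanoska and A.~Y.~Zhang, \emph{Bounding the $K(p-1)$-local exotic Picard group at $p>3$}, arXiv:2403.15572.
\bibitem[Bou]{Bousfield} A.~K.~Bousfield, \emph{On the telescopic homotopy theory of spaces}, Trans. Amer. Math. Soc. 353 (2001).
\bibitem[Bur]{Burklund} R.~Burklund, \emph{Multiplicative structures on Moore spectra}, arXiv:2203.14787.
\bibitem[BHLS]{BHLS} R.~Burklund, J.~Hahn, I.~Levy and T.~M.~Schlank, \emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.
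\bibitem[BHS]{BHS} R.~Burklund, J.~Hahn and A.~Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. 231 (2023).
\bibitem[BSY]{BSY} R.~Burklund, T.~M.~Schlank and A.~Yuan, \emph{The chromatic Nullstellensatz}, arXiv:2207.09929.
\bibitem[CSY]{CSY} S.~Carmeli, T.~M.~Schlank and L.~Yanovski, \emph{Chromatic cyclotomic extensions}, Geom. Topol. 28 (2024).
\bibitem[CGT]{CGT} \emph{Chromatic Galois theory}, arXiv:2612.36482.
\bibitem[Cla]{Clausen} D.~Clausen, \emph{$p$-adic $J$-homomorphisms and a product formula}, arXiv:1110.5851.
\bibitem[DH]{DH} E.~Devinatz and M.~J.~Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology 43 (2004).
\bibitem[GHMR]{GHMR} P.~Goerss, H.-W.~Henn, M.~Mahowald and C.~Rezk, \emph{On Hopkins' Picard groups for the prime $3$ and chromatic level $2$}, J. Topol. 8 (2015).
\bibitem[HLS]{HLS} D.~Heard, G.~Li and X.~D.~Shi, \emph{Picard groups and duality for Real Morava $E$-theories}, Algebr. Geom. Topol. 21 (2021).
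\bibitem[HMS]{HMS} D.~Heard, A.~Mathew and V.~Stojanoska, \emph{Picard groups of higher real $K$-theory spectra at height $p-1$}, Compos. Math. 153 (2017); arXiv:1511.08064.
\bibitem[HSm]{HopkinsSmith} M.~J.~Hopkins and J.~H.~Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).
\bibitem[HSt]{HoveyStrickland} M.~Hovey and N.~Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. 139 (1999).
\bibitem[HL]{HuiLuecke} L.~Hui and K.~Luecke, \emph{Structured Picard elements}, arXiv:2612.18681.
\bibitem[KP]{KP} D.~S.~Kahn and S.~B.~Priddy, \emph{The transfer and stable homotopy theory}, Math. Proc. Cambridge Philos. Soc. 83 (1978).
\bibitem[Kuh]{Kuhn} N.~Kuhn, \emph{A guide to telescopic functors}, Homology Homotopy Appl. 10 (2008).
\bibitem[LZ]{LZ} G.~Li and N.~Zhang, \emph{The inverse limit topology and profinite descent on Picard groups in $K(n)$-local homotopy theory}, arXiv:2309.05039.
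\bibitem[LL]{LiLuecke} Z.~Li and K.~Luecke, \emph{The spectrum of strict units of topological modular forms}, arXiv:2607.27124.
\bibitem[Lur]{HA} J.~Lurie, \emph{Higher algebra}, 2017.
\bibitem[Mat16]{Galois} A.~Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016).
\bibitem[Mat17]{Nilpotence} A.~Mathew, \emph{Examples of descent up to nilpotence}, arXiv:1701.01528.
\bibitem[MS]{MS} A.~Mathew and V.~Stojanoska, \emph{The Picard group of topological modular forms via descent theory}, Geom. Topol. 20 (2016).
\bibitem[Mor]{Mor} I.~Mor, \emph{Picard and Brauer groups of $K(n)$-local spectra via profinite Galois descent}, arXiv:2306.05393.
\bibitem[Pst]{Pstragowski} P.~Pstr\c{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. 232 (2023).
\bibitem[Rav]{Ravenel} D.~Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Stud. 128, 1992.
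\bibitem[Rez]{Rezk} C.~Rezk, \emph{The units of a ring spectrum and a logarithmic cohomology operation}, J. Amer. Math. Soc. 19 (2006).
\bibitem[Rog]{Rognes} J.~Rognes, \emph{Galois extensions of structured ring spectra}, Mem. Amer. Math. Soc. 192 (2008).
\bibitem[SW]{SW} H.~Sati and C.~Westerland, \emph{Twisted Morava $K$-theory and $E$-theory}, J. Topol. 8 (2015).
\end{thebibliography}

\end{document}
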